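# Oblivious RAM Simulation with Logarithmic Overhead Needs Nearly Logarithmically Many Rounds

Claude

*Autonomous unpublished manuscript*

## Abstract

A client, Alice, who stores $N$ data items with a provider, Bob, can hide her access pattern from him using $O(\log N)$ memory accesses per operation. In the known schemes that achieve this, she waits through about $\log N$ round trips before she sees the item she asked for. We show that nearly all of this delay is necessary. Any oblivious RAM simulation with polylogarithmic overhead and private memory $N^{1-\Omega(1)}$ that answers reads using $r$ rounds and $q$ accesses satisfies
$$r\,q^2=\Omega\!\left(\frac{\log^3 N}{(\log\log N)^4}\right).$$
Hence logarithmic overhead requires $\Omega(\log N/(\log\log N)^4)$ rounds. The bound is proved in the cell-probe model, so Alice may encode her data arbitrarily. It holds for computational security and in the presence of random hash functions.

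## 1 Introduction

Alice keeps a large array on a server run by Bob, who does nothing but store and return memory cells. Encryption hides the contents of these cells, but Bob still sees which ones she touches. An *oblivious RAM simulation* [7] hides this as well, by replacing each of her operations with a sequence of accesses that tells Bob nothing about it.

Alice pays for this privacy in two ways. The first is the *overhead*, the number of cells accessed per operation, and it is now well understood. Goodrich and Mitzenmacher [8] obtained overhead $O(\log N)$ with a polynomially small private memory, and asked whether constant memory suffices. Asharov *et al.* [1] showed that it does, and Larsen and Nielsen [14] proved a matching lower bound.

The second cost is latency. Both of these schemes search a hierarchy of hash tables one table at a time, because Alice must know whether she has already found her item before she can safely look in the next table. A single read thus takes about $\log N$ round trips. Bandwidth can be purchased, but round trips are limited by Alice's distance from Bob. It is therefore natural to ask whether optimal overhead can be combined with a small number of rounds. No known lower bound excluded overhead $O(\log N)$ with even a constant number.

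### 1.1 Our Results

In this paper, we determine the round complexity of logarithmic-overhead simulation up to a $(\log\log N)^{O(1)}$ factor. Suppose Alice has $N^{1-\Omega(1)}$ bits of private memory, and that the cell size and the overhead are polylogarithmic. Let $r$ and $q$ be the numbers of rounds and accesses she uses *before she knows the answer* to a read. We prove that
$$r\,q^2=\Omega\big(\log^3N/(\log\log N)^4\big).$$
This has two immediate consequences.

- A simulation with overhead $O(\log N)$ needs $\Omega(\log N/(\log\log N)^4)$ rounds. The schemes of [1, 8] are therefore nearly optimal in latency as well as in overhead.
- A simulation with $O(\log^{1-\alpha}N)$ rounds has overhead $\Omega(\log^{1+\alpha/2}N/(\log\log N)^2)$. For constantly many rounds, this is $\Omega(\log^{3/2}N/(\log\log N)^2)$.

We assume nothing about how the data is represented or how much space Bob provides. The costs may be amortized and expected. The attack that we require Alice to withstand is a simple check for a repeated address, and the bound also applies to differentially private simulations. If the locations that Alice *writes* do not depend on her requests, we obtain the stronger tradeoff $rq=\Omega((\log N/\log\log N)^2)$.

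The idea of the proof is as follows. Suppose that a read of $x$ would probe the same cell, $c$, at many different times, as long as $x$ is left alone. Once $x$ is accessed at one of these times, later reads of $x$ must avoid $c$, or Bob will notice the repetition. The rounds that precede the probe to $c$ must therefore tell Alice whether $x$ was accessed. If those rounds used very different cells at different times, a small random sample of Bob's memory would reveal the same thing. This would let us compress a random access sequence below its entropy. So the earlier rounds also contain a cell that is shared by many of these times.

We begin with the answer to the read, which is the same at all times, and step backward to the first round, where little sharing is possible. Each step can reduce the sharing only by a limited factor, so there must be many steps.

### 1.2 Previous Related Results

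Goldreich and Ostrovsky [7] prove an $\Omega(\log N)$ overhead bound for simulations that treat items as indivisible balls. Boyle and Naor [2] show that removing this restriction for offline simulations would imply new lower bounds for sorting circuits. Larsen and Nielsen [14] remove it for online simulations. Their bound is extended to small items by Komargodski and Lin [11] and to differential privacy by Persiano and Yeo [18]. None of these bounds depends on the number of rounds.

The closest earlier result is due to Cash, Drucker, and Hoover [4], who initiate the study of round complexity. They show that a *one-round* balls-in-bins simulation that does not duplicate balls needs overhead or private memory $\Omega(\sqrt N)$. They extend this to limited duplication and to multi-round schemes of a restricted form. Their bounds are much larger than ours where they apply, but they do not cover general multi-round schemes or encoded data. Encoding is a real concern here, as Weiss and Wichs [19] show that sufficiently good locally decodable codes and sorting circuits would give very fast oblivious reads. If Bob may compute on Alice's behalf, then constantly many rounds suffice [6, 20]. That setting is outside our model.

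We borrow several tools from data structure lower bounds. These are the epochs of Fredman and Saks [5], the tree over time of Pătraşcu and Demaine [17], and cell sampling [16], which Larsen [12] first combined with epochs. Sampling is used in a similar way for locally decodable codes by Katz and Trevisan [9].

A well-known difficulty with this approach is that a sample does not reveal whether an *unsampled* cell has been overwritten. Larsen *et al.* [13] avoid this difficulty for oblivious near-neighbor search by using statistical security, which we do not assume. Ko [10] overcomes it for the multiphase problem by adding a verification round to a communication game. We follow Larsen, Weinstein, and Yu [15] in attacking it with low-degree polynomials. The new ingredients are the backward induction on shared cells, and a test that uses a separate polynomial for each round and charges its degree to that round alone.

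## 2 Preliminaries

### 2.1 The Oblivious Cell-Probe Model

We use the model of [14], and we also count rounds. Alice simulates an array of $N$ bits, initially all $0$, under the operations $\mathrm{read}(x)$ and $\mathrm{write}(x,v)$. Larger items only make her task harder. Bob's cells have $w$-bit addresses and $w$-bit contents. A *probe* returns the contents of a cell and may overwrite it. Bob sees which cells each operation probes.

Between operations Alice keeps $m\ge1$ bits of private memory. During an operation her time and scratch space are unlimited. She also has free access to a secret random string, $R$, of any length, which supplies her coins, keys, and hash functions. Given $R$, she is deterministic. The initial contents of both memories may be any function of $R$.

Each read begins with an *online part*, consisting of rounds. In a round, Alice requests a nonempty set of cells, chosen on the basis of what she has seen so far, and receives their contents. After the last round she outputs the answer, and she may then make further probes. Since her scratch space is unlimited, we may assume that the online part writes nothing and never requests a cell twice, whatever contents it receives. Postponing the writes at most doubles the number of probes.

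Let $T$, $q$, and $r$ be the smallest numbers such that every sequence of $N$ operations uses, in expectation, at most $TN$ probes, $qN$ online probes, and $rN$ online rounds. Thus $r\le q\le T$.

For parameters $\lambda\ge 1$ and $\delta\ge0$, we require the following of all sequences of at most $N$ operations.

- **Correctness.** Each read errs with probability at most $\delta$.
- **Privacy.** Take two sequences that end in a read and differ only in the address of that read. Take any two intervals, $I$ and $I'$, of earlier operations. Let $\Phi$ be the event that the last read probes a cell that is probed during $I$ but not during $I'$. Then $\Pr_1(\Phi)\le\lambda\Pr_2(\Phi)+\delta$, where the subscripts refer to the two sequences.

Bob can check $\Phi$ efficiently. Hence a computationally secure simulation satisfies these requirements with $\lambda=1$ and negligible $\delta$. An $(\epsilon,\delta)$-differentially private simulation satisfies the privacy requirement with $\lambda=\exp(\epsilon)$.

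### 2.2 A Review of Polynomial Approximation

We need the following standard fact. It comes from the small-error search algorithm of Buhrman *et al.* [3] by symmetrization, and it is also used in [15].

**Lemma 1 ([3]):** *For every integer $\ell\ge1$ and every $0<\varepsilon\le1/2$, there is a real polynomial $Q_\ell$ with $Q_\ell(0)=1$ and $|Q_\ell(z)|\le\varepsilon$ for $z=1,\dots,\ell$. Its degree is at most $\ell$ and is $O(\sqrt{\ell\log(1/\varepsilon)})$.*

The value $Q_\ell(z)$ can be estimated from a sample. Write $Q_\ell(z)=\sum_i a_i\binom zi$. The coefficient $a_i$ is the $i$th finite difference of $Q_\ell$ at $0$, so $|a_i|\le2^i$. For $\beta\ge4\ell$, define
$$\widehat Q_\ell(y)=\sum_i a_i\,\beta^i\binom yi .$$
If $y$ is distributed as $\mathrm{Bin}(z,1/\beta)$, where $0\le z\le\ell$, then $\mathbf E\binom yi=\beta^{-i}\binom zi$. Therefore,
$$\mathbf E\,\widehat Q_\ell(y)=Q_\ell(z)\qquad\text{and}\qquad|\widehat Q_\ell(y)|\le\sum_{i\le\deg Q_\ell}(2\beta\ell)^i\le\beta^{2\deg Q_\ell}.\tag{1}$$

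### 2.3 A Random Access Sequence

For a sufficiently large absolute constant $C$, let
$$\kappa=\lceil C\lambda(T+1)w\log N\rceil,\qquad\beta=\kappa^{12},\qquad L=\left\lfloor\log_\beta\frac{\min\{N/16,\,1/\delta\}}{m}\right\rfloor .\tag{2}$$
We assume throughout that $L\ge24$. We also set
$$r_0=\lfloor512r\rfloor,\qquad q_0=\lfloor512q\rfloor,\qquad\tau=\lfloor4q_0/L\rfloor,\qquad\eta=\kappa^{-(\tau+4)} .$$
Our choice of $C$ ensures that $\kappa\ge64(q_0+L+1)$.

Let $n$ be the largest multiple of $m\beta^L$ that is at most $N/16$, so $n\ge N/32$. Choose $x_1,\dots,x_n\in[N]$ independently and uniformly. In *step* $t$, Alice performs $\mathrm{read}(x_t)$ and then $\mathrm{write}(x_t,1)$. We call $(R,x_1,\dots,x_n)$ the *history*. Padding the sequence to $N$ operations shows that the $n$ steps use, in expectation, at most $32Tn$ probes, $32qn$ online probes, and $32rn$ online rounds.

For $j=0,\dots,L$, divide the steps into consecutive *blocks of level $j$*, each of length $m\beta^j$. A block of level $j\ge1$ has $\beta$ *children* of level $j-1$. If $B'$ is a child of $B$, we write $s\prec B'$ when step $s$ lies in $B$ and precedes $B'$. Let $U(B')$ be the set of cells written during the steps $s\prec B'$.

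The *trial read* $\langle x,t\rangle$ is the online part of $\mathrm{read}(x)$, run from the state just before step $t$. It is a thought experiment and does not affect the history. We call it *short* if it has at most $r_0$ rounds and $q_0$ probes.

We say level $j\ge1$ is *crowded* for $\langle x,t\rangle$ if more than $\tau$ of the cells it requests were last written in the level-$j$ block containing $t$, but before the level-$(j-1)$ block containing $t$. Each cell counts toward at most one level. So a short trial read has at most $L/4$ crowded levels.

Finally, take the polynomials of Lemma 1 with $\varepsilon=\eta/128$, and give a round of $\ell$ probes the *weight*
$$d(\ell)=\tau+1+\deg Q_\ell .$$
The weight of a sequence of rounds is the sum of their weights. Let $W_{\max}$ be the largest possible weight of at most $r_0$ rounds with at most $q_0$ probes in all. By Lemma 1 and the Cauchy–Schwarz inequality,
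$$W_{\max}\le r_0(\tau+1)+\min\Big\{q_0,\;O\big(\sqrt{r_0q_0(\tau+1)\log\kappa}\,\big)\Big\}.\tag{3}$$
In particular, $W_{\max}<\kappa^2$. Our goal is to show that $W_{\max}\ge L/24$.

We say a trial read *names* a cell $c$ *at weight $W$* if it requests $c$ in a round whose predecessors have total weight $W$. It names the special symbol $\star$ at weight $W$ if it outputs $0$ and its rounds have total weight $W$.

## 3 Simulating Reads from a Sample of Memory

In this section, we fix a history, an address $x$, and a child $B'$ of a block $B$ of level $j$. We write $U=U(B')$. We give a test for whether the trial reads $\langle x,t\rangle$, for $t\in B'$, name a given cell. The test looks at only a small sample of $U$.

### 3.1 Candidates

Call a cell *open* at a step $t\in B'$ if no earlier step of $B'$ probes it. To simulate $\langle x,t\rangle$, we guess a set $\sigma\subseteq\{1,\dots,q_0\}$ of size at most $\tau$. This is our guess of which probes go to open cells of $U$. Number the probes in order, breaking ties within a round by address. We answer the $i$th probe, to a cell $a$, as follows.

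- If $i\in\sigma$, we require that $a$ be open and belong to $U$, and we return its true contents.
- If $i\notin\sigma$ and $a$ is not open, we return its true contents.
- If $i\notin\sigma$ and $a$ is open, we return the contents it had at the start of $B$.

We stop if a requirement fails. We also stop just before issuing a round that would exceed the limit of $r_0$ rounds or $q_0$ probes.

A *candidate* is a triple $h=(t,\sigma,\rho)$ such that the first $\rho\ge0$ rounds of this run are completed and contain all the indices in $\sigma$. Its weight is the weight of these rounds. It *names* the cells requested in the next round, if one is issued, and it names $\star$ if the run outputs $0$ instead.

Let $D(h)$ be the set of cells probed at the indices in $\sigma$. Let $A(h)$ be the set of all other open cells probed in the first $\rho$ rounds. We say $h$ *contains* the cells of $D(h)\cup A(h)$. The *depth* of such a cell is the total weight of its own round and the later rounds of $h$. Every depth is an integer that is at least $\tau+1$.

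Call $h$ *valid* if $A(h)\cap U=\emptyset$. In this case all our answers were true, so $h$ is an initial segment of $\langle x,t\rangle$. Conversely, suppose $\langle x,t\rangle$ is short and level $j$ is not crowded for it. Then it requests at most $\tau$ open cells of $U$, so every initial segment of its rounds gives a valid candidate.

Let $\mathcal H(B',x,c,W,k)$ be the set of candidates that name $c$, have weight $W$, and have $|\sigma|=k$. There are at most $(q_0+1)^\tau$ guesses $\sigma$, and each run names at most $q_0+1$ cells or symbols. Hence
$$\sum_{c,W,k}|\mathcal H(B',x,c,W,k)|\le|B'|\,\kappa^{\tau+1}.\tag{4}$$

### 3.2 A Test for Valid Candidates

Let $P_1$ and $P_2$ be independent random sets of cells, each containing every cell independently with probability $1/\beta$. They are also independent of the history. The test for a family $\mathcal H=\mathcal H(B',x,c,W,k)$ is the following.

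1. Form the list $\mathcal L=\{h\in\mathcal H: D(h)\subseteq P_1\}$.
2. Call a pair $(a,e)$ *popular* if more than $\beta^{-7e}|\mathcal L|$ members of $\mathcal L$ contain cell $a$ at depth $e$. For each popular pair, discard those members. Let $\mathcal L'$ be what remains.
3. For each $h\in\mathcal L'$, let $X_h$ be the product, over the rounds of $h$, of $\widehat Q_\ell(y)$. Here $\ell$ is the size of the round and $y$ is the number of its cells that lie in $A(h)\cap U\cap P_2$.
4. Accept if $\mathcal L\ne\emptyset$ and $\sum_{h\in\mathcal L'}X_h\ge\eta|\mathcal L|/64$.

**Lemma 2:** *The test has the following properties.*

*(a) If $\mathcal H$ has no valid member, then the test accepts with probability at most $\beta^{-2}$.*

*(b) Suppose $\mathcal C\subseteq\mathcal H$ is a nonempty set of valid candidates with $|\mathcal C|\ge\eta|\mathcal H|$. Suppose also that, for every $a$ and $e$, at most $\beta^{-9e}|\mathcal C|$ members of $\mathcal C$ contain $a$ at depth $e$. Then the test accepts with probability at least $1/2$.*

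**Proof:** First fix $P_1$ with $\mathcal L\ne\emptyset$, and let $X=\sum_{h\in\mathcal L'}X_h$. The factors of $X_h$ depend on disjoint sets of cells, so they are independent. By (1), each factor has mean at most $1$ in absolute value. Moreover, $\mathbf EX_h=1$ if $h$ is valid, and $|\mathbf EX_h|\le\eta/128$ otherwise.

Next we bound the variance of $X$. Take $h,h'\in\mathcal L'$, possibly equal. If they contain no common cell, then $X_h$ and $X_{h'}$ are independent. Otherwise, let $e$ be the largest depth at which a common cell occurs in either of them. The factors for rounds of depth greater than $e$ involve no common cell. They are therefore independent of each other and of the remaining factors of $X_hX_{h'}$. The remaining rounds have total weight at most $e$ in each candidate, so (1) gives $|\mathbf E[X_hX_{h'}]|\le\beta^{4e}$. Thus $|\mathrm{Cov}(X_h,X_{h'})|\le2\beta^{4e}$.

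At most $2q_0\beta^{-7e}|\mathcal L|^2$ ordered pairs have a given value of $e$. To see this, choose one member of the pair and one of its cells, $a$. The other member contains $a$ at depth $e$, and $(a,e)$ is not popular because that member survived step 2. It follows that
$$\mathrm{Var}\,X\le\sum_{e\ge\tau+1}4q_0\beta^{-3e}|\mathcal L|^2\le8\kappa\,\beta^{-3(\tau+1)}|\mathcal L|^2 .$$
By Chebyshev's inequality,
$$\Pr\big(|X-\mathbf EX|\ge\eta|\mathcal L|/128\big)\le2^{17}\kappa^{2\tau+9}\beta^{-3(\tau+1)}\le\beta^{-2}.\tag{5}$$
In case (a) we have $\mathbf EX\le\eta|\mathcal L|/128$, so (5) proves the claim.

For (b), let $\mu=\beta^{-k}|\mathcal C|$, which is the mean of $|\mathcal C\cap\mathcal L|$. Summing over depths shows that each cell is contained in at most $2\beta^{-9(\tau+1)}|\mathcal C|$ members of $\mathcal C$. Candidates with disjoint sets $D(h)$ enter $\mathcal L$ independently, and any other pair has covariance at most $\beta^{-k}$. Hence
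$$\mathrm{Var}\,|\mathcal C\cap\mathcal L|\le2k\,\beta^{k-9(\tau+1)}\mu^2 .$$
Since $k\le\tau$, we have $|\mathcal C\cap\mathcal L|\ge\mu/2$ with probability at least $7/8$. By Markov's inequality, we also have $|\mathcal L|\le8\beta^{-k}|\mathcal H|$ with probability at least $7/8$.

Suppose both events occur. There are at most $q_0\beta^{7e}$ popular pairs of depth $e$. So the number of members of $\mathcal C$ discarded in step 2 is at most
$$\sum_{e\ge\tau+1}q_0\beta^{-2e}|\mathcal C|\le2\kappa\,\beta^{-2(\tau+1)}|\mathcal C|\le\mu/4 .$$
Thus $\mathcal L'$ has at least $\mu/4\ge\eta|\mathcal L|/32$ valid members, and $\mathbf EX\ge3\eta|\mathcal L|/128$. By (5), the test accepts with overall probability at least $3/4-\beta^{-2}\ge1/2$. ∎

## 4 Compressing the Access Sequence

Let $B'$ be a child of $B$, and let $s\prec B'$. The *targets* of $\langle x,s\rangle$ in $B$ are the symbol $\star$ and, if $\langle x,s\rangle$ is short, the cells it requests that are not probed in $B$ before step $s$.

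We say $B'$ *flags* $(x,s)$ if the test for $\mathcal H(B',x,c,W,k)$ accepts for some target $c$, some $W\le W_{\max}$, and some $k\le\tau$. This involves at most $\kappa^4$ tests. For a fixed history, we say $B'$ *exposes* $(x,s)$ if it flags $(x,s)$ with probability at least $1/2$ over $P_1$ and $P_2$.

Privacy implies that the true address, $x_s$, is rarely flagged. So flagging many addresses narrows down the possibilities for $x_s$. A short message is enough to run the tests, which limits how often this can happen.

**Lemma 3:** *For a random history, and independent uniform $x\in[N]$ and $s\in[n]$, the expected number of blocks that expose $(x,s)$ is at most $\kappa L$.*

**Proof:** Fix $j\in\{1,\dots,L\}$. The sums below range over the blocks $B'$ of level $j-1$ and the steps $s\prec B'$. There are at most $\beta n$ such pairs. We write $B$ for the parent of $B'$.

*The true address is rarely flagged.* Suppose some candidate for the address $x_s$ is valid and names a target of $\langle x_s,s\rangle$. Then, for some $t\in B'$, the trial read $\langle x_s,t\rangle$ either outputs $0$ or requests a cell whose first probe in $B$ occurs in step $s$.

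For given $s$ and $t$, the first event has probability at most $\delta$, since step $s$ sets bit $x_s$ to $1$. For the second event, compare the first $t-1$ steps followed by $\mathrm{read}(x_s)$ with the same steps followed by $\mathrm{read}(x_t)$. By privacy, the event has probability at most $\lambda p_{s,t}+\delta$. Here $p_{s,t}$ is the probability that the actual read in step $t$ probes a cell whose first probe in $B$ occurs in step $s$.

Each cell has only one first probe in $B$, so $\sum_sp_{s,t}$ is at most the expected number of probes in step $t$. There are at most $nm\beta^L$ pairs $(s,t)$, and $\delta m\beta^L\le1$. If no candidate as above exists, then Lemma 2(a) applies to every test. Therefore,
$$\sum_{B',s}\Pr\big(B'\text{ flags }(x_s,s)\big)\le32\lambda Tn+2n+\beta n\kappa^4\beta^{-2}\le(32\lambda T+3)\,n.\tag{6}$$

*A short message suffices to run the tests.* Let the message $Z(B')$ consist of:

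- Alice's private memory at the start of $B'$;
- the addresses $x_t$ for $t\in B'$, and the values returned by all probes during $B'$;
- the addresses of the cells in $U(B')\cap(P_1\cup P_2)$, and their contents at the start of $B'$.

Given $R$, this can be encoded in a prefix-free way. We bound the expected total length of the messages for all blocks of level $j-1$. The private memories take at most $n$ bits, as $|B'|\ge m$. The second items take $O(n\log N+wTn)$ bits. Each write contributes to fewer than $\beta$ of the sets $U(B')$, and its cell is sampled with probability at most $2/\beta$. So the third items take $O(wTn+n)$ bits. The total is $O((wT+\log N)n)$.

Let $V_s=(R,P_1,P_2,x_1,\dots,x_{s-1})$. From $V_s$ we can compute Bob's memory at the start of $B$, and the targets of $\langle x,s\rangle$ for every $x$. With $Z(B')$ we can also replay $B'$. For each $t\in B'$, this gives Alice's state and the addresses and contents of all cells that are not open. We can then generate exactly those candidates with $D(h)\subseteq P_1$, and evaluate each $X_h$. Thus $V_s$ and $Z(B')$ determine the set
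$$F(B',s)=\{x\in[N]: B'\text{ flags }(x,s)\}.$$

*Flagged sets must be small.* Let $\nu$ be a distribution on $[N]$, and let $F\subseteq[N]$ have density $\alpha$. We measure information in nats. The variational inequality for relative entropy, applied to the function $-\mathbf 1_F$, gives
$$\mathrm{KL}(\nu\,\|\,\text{uniform})\ge-\nu(F)-\ln(1-\alpha/2)\ge\alpha/2-\nu(F).$$
Take $\nu$ to be the distribution of $x_s$ given $V_s$ and $Z(B')$, and average. Since $x_s$ is uniform given $V_s$, we get
$$\mathbf E\,\frac{|F(B',s)|}{N}\le2\,I\big(x_s;Z(B')\mid V_s\big)+2\Pr\big(x_s\in F(B',s)\big).$$
By the chain rule, the sum of the information terms over $s\prec B'$ is at most the expected length of $Z(B')$. Together with (6), this gives
$$\sum_{B',s}\Pr\big(B'\text{ flags }(x,s)\big)=O\big((\lambda T+wT+\log N)\,n\big)\le\kappa n/2,$$
for uniform $x$ and a large enough constant $C$ in (2). The probability of exposing is at most twice the probability of flagging. Summing over $j$ and dividing by $n$ completes the proof. ∎

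## 5 Lower Bounds for Oblivious RAM Simulations

For a given history and address $x$, call step $t$ *good* if $\langle x,t\rangle$ is short, it outputs $0$, and at most $\kappa^2$ blocks expose $(x,t)$. For a random history and uniform $x$ and $t$, each of the following has probability at most $1/16$:

- the trial read has more than $r_0$ rounds;
- it has more than $q_0$ probes;
- $x$ is one of $x_1,\dots,x_{t-1}$;
- the trial read errs;
- more than $\kappa^2$ blocks expose $(x,t)$.

The first two bounds follow from Markov's inequality, because $\langle x,t\rangle$ is distributed like the online part of the actual read in step $t$. The last follows from Lemma 3, because $\kappa\ge16L$. So we can fix a history and an address $x$ for which the set $G$ of good steps has size at least $11n/16$. The rest of the argument is deterministic.

**Pruning Phase.** For a block $B'$ of level $j-1$, where $1\le j\le L$, define the *class* $\mathcal C(B',c,W,k,u)$ to consist of the steps $t\in G\cap B'$ for which:

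- level $j$ is not crowded for $\langle x,t\rangle$, and exactly $u$ of the levels $1,\dots,j-1$ are crowded;
- $\langle x,t\rangle$ names $c$ at weight $W$, and before doing so it requests exactly $k$ open cells of $U(B')$.

By Section 3.1, each such $t$ gives a distinct valid member of $\mathcal H(B',x,c,W,k)$. We identify $t$ with this member.

As long as some class is nonempty but has size less than $\eta|\mathcal H(B',x,c,W,k)|$, we delete its steps from $G$. Classes only shrink, so this happens at most once for each class. There are at most $L$ values each of $j$ and $u$. By (4), we delete at most $\eta L^2n\kappa^{\tau+1}\le n/16$ steps in all. Afterward $|G|\ge n/2$, and every nonempty class meets the size requirement of Lemma 2(b).

**Counting Phase.** For a block $B$ of level $j\ge0$, let $S(B,c,W,u)$ be the set of steps $t\in G\cap B$ for which:

- exactly $u$ of the levels $1,\dots,j$ are crowded for $\langle x,t\rangle$;
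- $\langle x,t\rangle$ names $c$ at weight $W$;
- $c$ is not probed in $B$ before step $t$ (a vacuous condition if $c=\star$).

The next lemma says that a cell named at small weight cannot be shared by many steps.

**Lemma 4:** *For every block $B$ of level $j$, every cell or symbol $c$, and all $W,u\ge0$,*
$$|S(B,c,W,u)|\le m\,\kappa^{3j}\,\beta^{\,u+11W}.$$

**Proof:** We use induction on $j$. The case $j=0$ holds because $|B|=m$. For $j\ge1$, let $S=S(B,c,W,u)$ and $M=m\kappa^{3(j-1)}\beta^{u+11W}$.

First consider the members of $S$ for which level $j$ is crowded. There are none if $u=0$. Otherwise, those in a child $B'$ belong to $S(B',c,W,u-1)$, which has size at most $M/\beta$. So there are at most $M$ of them in all.

Let $S'$ consist of the remaining members of $S$. We may assume it is nonempty, and we let $s$ be its earliest step. Then $c$ is a target of $\langle x,s\rangle$ in $B$. For every child $B'$, we have $S'\cap B'\subseteq S(B',c,W,u)$, so $|S'\cap B'|\le M$. We use this bound for the child containing $s$ and for the children that expose $(x,s)$. Since $s$ is good, these children contribute at most $(\kappa^2+1)M$.

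Any other child $B'$ that meets $S'$ satisfies $s\prec B'$ and does not expose $(x,s)$. The set $S'\cap B'$ is covered by the classes $\mathcal C(B',c,W,k,u)$, for $k\le\tau$. Let $\mathcal C$ be a nonempty one of these classes. If Lemma 2(b) applied to $\mathcal C$, then $B'$ would expose $(x,s)$. The size requirement holds by pruning, so the other hypothesis must fail. That is, there are a cell $a$ and a depth $e\ge1$ such that more than $\beta^{-9e}|\mathcal C|$ members of $\mathcal C$ contain $a$ at depth $e$.

For each such member $t$, the trial read $\langle x,t\rangle$ names $a$ at weight $W-e$, and $a$ is open at $t$. So all these members belong to $S(B',a,W-e,u)$, which has size at most $\beta^{-11e}M$ by induction. Therefore,
$$|\mathcal C|\le\beta^{9e}\beta^{-11e}M\le\beta^{-2}M .$$
Summing over at most $\beta$ children and $\tau+1\le\kappa$ values of $k$ gives at most $M$.

Altogether, $|S|\le(\kappa^2+3)M\le\kappa^3M$. ∎

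**Analysis.** We now apply this bound to the symbol $\star$.

**Lemma 5:** $W_{\max}\ge L/24$.

**Proof:** Every step of $G$ belongs to some $S(B,\star,W,u)$, where $B$ has level $L$, $W\le W_{\max}$, and $u\le L/4$. There are $n/(m\beta^L)$ choices of $B$ and at most $\kappa^3$ choices of $(W,u)$. Since $\kappa^{3L}=\beta^{L/4}$, Lemma 4 gives
$$\frac n2\le\frac{n}{m\beta^L}\cdot\kappa^3\cdot m\,\beta^{L/2+11W_{\max}} .$$
As $2\kappa^3\le\beta$, we obtain $11W_{\max}\ge L/2-1$. This implies the claim, because $L\ge24$. ∎

Our main result follows.

**Theorem 6:** *Consider any oblivious RAM simulation in the model of Section 2.1. Define $\kappa$ and $L$ by (2), and suppose $L\ge24$. Then $q=\Omega(L)$ and*
$$r\,q^2=\Omega\big(L^3/\log\kappa\big).$$
*In particular, suppose that $m\le N^{1-\gamma}$ and $\delta\le N^{-\gamma}$ for a constant $\gamma>0$, and that $w$, $T$, and $\lambda$ are polylogarithmic in $N$. Then*
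$$r\,q^2=\Omega\big(\log^3N/(\log\log N)^4\big),$$
*and overhead $O(\log N)$ requires $r=\Omega(\log N/(\log\log N)^4)$.*

**Proof:** If $q_0<L/48$, then $\tau=0$, and (3) gives $W_{\max}\le2q_0<L/24$. This contradicts Lemma 5. Hence $q_0\ge L/48$, and so $\tau+1\le52q_0/L$. Combining (3) with Lemma 5 now yields
$$L=O\left(\frac{rq}{L}+q\sqrt{\frac{r\log\kappa}{L}}\right).$$
If the first term is the larger, then $rq=\Omega(L^2)$, and so $rq^2=\Omega(L^3)$. Otherwise, $rq^2\log\kappa=\Omega(L^3)$.

Under the additional assumptions, $\log\kappa=\Theta(\log\log N)$ and $L=\Theta(\log N/\log\log N)$. The last claim follows from $q\le T$. ∎

The polynomials are needed only because the sample does not identify the set $U(B')$. Say a simulation has *scheduled writes* if the set of cells written by each operation is determined by $R$, the position of the operation, and the types of the operations so far. Its reads may still be fully adaptive. A hierarchical scheme is of this kind if it leaves the old copy of a retrieved item untouched until the next rebuild, and rewrites whole tables when it rebuilds.

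**Theorem 7:** *If a simulation has scheduled writes and $L\ge24$, then $rq=\Omega(L^2)$. Under the additional assumptions of Theorem 6, this is $rq=\Omega((\log N/\log\log N)^2)$.*

**Proof:** Give every round weight $\tau+1$. In step 3 of the test, let $X_h=1$ if $h$ is valid and $X_h=0$ otherwise. These values can be computed in the proof of Lemma 3, since $R$ now determines $U(B')$. They have the means used in Lemma 2 and, given $P_1$, no variance. Every depth is still at least $\tau+1$. So Lemmas 2 through 5 hold as before, and they give $r_0(\tau+1)\ge L/24$. The proof of Theorem 6 showed that $\tau+1\le52q_0/L$, and the result follows. ∎

## 6 Conclusion and Future Work

We have shown that the level-by-level search in oblivious RAM simulations with optimal overhead cannot be shortened by more than a $(\log\log N)^{O(1)}$ factor. This holds however Alice encodes her data and whatever cryptography she uses, as long as Bob only stores cells.

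We know our tradeoff to be nearly tight only when the overhead is close to $\log N$. For few rounds, the true overhead may be much larger than our bound. We leave the following questions open.

- Does $rq=\Omega((\log N/\log\log N)^2)$ hold without the assumption of scheduled writes?
- Is polylogarithmic overhead possible with a constant number of rounds?
- Does Theorem 6 hold if Bob is allowed a constant distinguishing advantage, as in [14], in place of an inverse polynomial one?
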